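\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Sph}{\mathbb S}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\id}{\mathrm{Id}}

\title{$\mathcal C^0$-rigidity of simply connected symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed simply connected symplectic $4$-manifold is determined, up to symplectomorphism, by its underlying topological symplectic structure. More precisely, a homeomorphism between two such manifolds which is locally a uniform limit of symplectic embeddings is homotopic to a symplectomorphism. This follows from a $\mathcal C^0$ version of Moser's stability theorem. The proof combines a flexibility statement, which glues local symplectic approximations over any null-homotopic subset, with a rigidity statement, which removes singularities along a normal crossing divisor.
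\end{abstract}

\section{Introduction}

The theorem of Eliashberg and Gromov says that a diffeomorphism which is a uniform limit of symplectic embeddings preserves the symplectic form. It justifies the following terminology. A homeomorphism between symplectic manifolds is \emph{locally symplectic} if every point has a neighbourhood on which it is a uniform limit of symplectic embeddings. Manifolds with an atlas whose transition maps are locally symplectic are called \emph{topological symplectic manifolds}. Their isomorphisms are the locally symplectic homeomorphisms (see \cite{CZ}).

Buhovsky and Opshtein \cite{BO} asked how much symplectic geometry survives the passage to the $\mathcal C^0$ category. In particular, they asked whether a submanifold and its image, when both are smooth, must be symplectomorphic, and they showed that this fails in codimension $4$. Their homeomorphisms are approximated by one global sequence of symplectic embeddings, so for a closed ambient manifold there is nothing to ask. With the local definition, the question for the ambient manifold becomes the symplectic analogue of the Hauptvermutung.

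\begin{question}\label{q:haupt}
Suppose that two closed symplectic manifolds are isomorphic as topological symplectic manifolds. Are they symplectomorphic? Are they at least diffeomorphic?
\end{question}

The difficulty is that approximations chosen on overlapping open sets are only $\mathcal C^0$-close to each other, and neither generating functions nor Moser's method can be used to patch them. The closest earlier result is due to Cristofaro-Gardiner and Zhang.

\begin{thm*}[\cite{CZ}]
A locally symplectic homeomorphism between symplectic $4$-manifolds is isotopic to a bi-Lipschitz homeomorphism.
\end{thm*}

Combined with the gauge theory of Donaldson and Sullivan \cite{DS}, this distinguishes some homeomorphic $4$-manifolds as topological symplectic manifolds. It does not produce a diffeomorphism, and it retains no information about the symplectic form.

\subsection{Main results}

We answer question \ref{q:haupt} for simply connected $4$-manifolds.

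\begin{thm}\label{thm:main}
Every locally symplectic homeomorphism $h:(M,\om)\to(M',\om')$ between closed simply connected symplectic $4$-manifolds is homotopic to a symplectomorphism.
\end{thm}

For these manifolds, the diffeomorphism type, the classes $[\om]$ and $c_1$, and the Seiberg--Witten and Gromov--Witten invariants are therefore invariants of the topological symplectic structure. Inequivalent symplectic forms on one smooth manifold, such as those of \cite{MT}, remain inequivalent in the $\mathcal C^0$ category.

Theorem \ref{thm:main} is a special case of a stability statement. Let $(M,\om)$ be a connected symplectic manifold. Let $(M_k,\om_k)$ be a sequence of symplectic manifolds with the same underlying topological space as $M$. Their smooth structures are arbitrary. Uniform convergence of maps into $M_k$ refers to a fixed Riemannian distance on $M$.

\begin{definition}\label{def:approx}
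A compact set $K\subset M$ is \emph{approximable} if there are an open set $U\supset K$ and, for large $k$, symplectic immersions $(U,\om)\to M_k$ which converge uniformly to the inclusion. The sequence $(M_k)$ \emph{converges locally} to $M$ if every point of $M$ is approximable.
\end{definition}

Thus local convergence means that Darboux charts of $M_k$ converge uniformly to Darboux charts of $M$. No bound on derivatives is assumed.

\begin{thm}[$\mathcal C^0$ Moser stability]\label{thm:stab}
Let $M$ be a closed simply connected symplectic $4$-manifold, and suppose that $(M_k)$ converges locally to $M$. Then $[\om_k]\to[\om]$, and for large $k$ there is a diffeomorphism $F_k:M\to M_k$, homotopic to the identity, such that $F_k^*\om_k$ is joined to $\om$ by a path of symplectic forms. If $[\om_k]=[\om]$, then $F_k$ can be chosen symplectic.
\end{thm}

The proof has two parts. The first is a flexibility result, valid in all dimensions.

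\begin{thm}\label{thm:flex}
Suppose that $(M_k)$ converges locally to $M$. Let $U\subset M$ be an open set whose inclusion is null-homotopic. Then every compact subset of $U$ is approximable.
\end{thm}

There is no restriction on the symplectic size or shape of $U$. We shall apply the theorem to the complement of a divisor. By a \emph{divisor} in a symplectic $4$-manifold we mean a finite union of closed connected embedded symplectic surfaces of positive genus, which meet $\om$-orthogonally and have no triple points. The second part is a rigidity result, valid for any fundamental group.

\begin{thm}\label{thm:rig}
Let $M$ be a closed connected symplectic $4$-manifold and $D\subset M$ a divisor. Suppose that $(M_k)$ converges locally to $M$ and that every compact subset of $M\setminus D$ is approximable. Then the conclusions of theorem \ref{thm:stab} hold.
\end{thm}

Several of the devices we use are borrowed. Area-preserving immersions of a large surface into a small disc drive the flexibility theorem of \cite{BO}. Moving a submanifold by a Hamiltonian which is monotone along its characteristics goes back to \cite{LS}. Our divisor is a variant of Opshtein's singular polarizations \cite{Op}. Chekanov's theorem is already applied to $\mathcal C^0$ questions in \cite{BO}. The use of foliations by holomorphic spheres, followed by an enlargement of the base, is modelled on the classification of ruled surfaces \cite{Gr,Mc,LM}.

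\subsection{Further questions}

Simple connectivity is used only to find a divisor with null-homotopic complement. We do not know whether it is necessary.

\begin{question}
Does theorem \ref{thm:main} hold for every fundamental group?
\end{question}

Our construction gives up $\mathcal C^0$-control along the divisor, so it also leaves the following open.

\begin{question}
In the setting of theorem \ref{thm:main}, is $h$ a uniform limit of symplectomorphisms?
\end{question}

\subsection{Organization of the paper}

Theorem \ref{thm:flex} is proved in section \ref{sec:flex} and theorem \ref{thm:rig} in section \ref{sec:rig}. These two sections are independent. In section \ref{sec:end} we construct the divisor and deduce theorems \ref{thm:main} and \ref{thm:stab}. The results quoted from the literature are stated in appendix \ref{app}, and referred to as (A1)--(A8).

\subsection{Notations and conventions}

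We write $\D(a)\subset\mathbb C$ for the open disc of area $a$ centred at $0$. All immersions in section \ref{sec:flex} are equidimensional. The next lemma shows that the immersions in definition \ref{def:approx} are automatically embeddings near $K$.

\begin{lemma}\label{le:deg}
Let $U\subset M$ be open and let $f_k:U\to M_k$ be symplectic immersions converging uniformly to the inclusion. If $K\subset U$ is compact, then for large $k$ the map $f_k$ is injective on $K$, and $K\subset f_k(U)$.
\end{lemma}

\begin{proof}
Choose open sets $K\subset U_1\Subset U_2\Subset U$. For large $k$ we have $f_k(K)\subset U_1$, and $f_k|_{U_2}$ has degree $1$ over each point of $U_1$. All local degrees of $f_k$ have the same sign, because $f_k$ is symplectic and $M$ is connected. So each point of $U_1$ has exactly one preimage in $U_2$.
\end{proof}

\section{Flexibility on null-homotopic subsets}\label{sec:flex}

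In this section $(M_k)$ converges locally to $M$, and $\dim M=2n$. Let $\iota:V\to M$ be an immersion of a manifold without boundary. We equip $V$ with the form $\iota^*\om$. We say that $\iota$ is \emph{approximable near} a compact set $K\subset V$ if, on some neighbourhood of $K$, it is a uniform limit of symplectic immersions into $M_k$.

\subsection{Proof of theorem \ref{thm:flex}}

We use two lemmas, which are proved in the next paragraph.

\begin{lemma}\label{le:ham}
Let $g$ be the time-one map of a compactly supported Hamiltonian on $V$. Then $\iota$ is approximable near $K$ if and only if it is approximable near $g(K)$.
\end{lemma}

\begin{lemma}\label{le:collar}
Let $W\subset V$ be a compact domain with smooth boundary. If $\iota$ is approximable near every compact subset of $\Int W$, then it is approximable near $W$.
\end{lemma}

Let $K\subset U$ be compact. Let $V\supset K$ be the interior of a compact smooth domain in $U$. No component of $V$ is closed, since a closed manifold is not contractible. A collar of the boundary gives a smooth, strictly increasing exhaustion of $V$ by compact domains $V_t$, $t\in[0,\infty)$. Call an immersion $V\to M$ \emph{good} if it is approximable near every compact subset of $V$.

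An immersion which is approximable near $V_0$ is good. Indeed, the set of $t$ such that it is approximable near $V_t$ is an interval containing $0$. This interval is open in $[0,\infty)$ by definition, and closed by lemma \ref{le:collar}.

It follows that goodness is invariant under smooth regular homotopy. Let $\iota_t:V\to M$, $t\in[0,1]$, be such a homotopy. If $|s-t|$ is small enough, the inverse function theorem gives $\iota_s=\iota_t\circ u$ near $V_0$, where $u$ is an immersion into $V$ close to the inclusion. Then $u^*(\iota_t^*\om)=\iota_s^*\om$. If $\iota_t$ is good, composing its approximations with $u$ shows that $\iota_s$ is approximable near $V_0$, hence good. Note that the forms $\iota_t^*\om$ are allowed to vary with $t$.

Now contract the inclusion $V\to M$ to a point $x$, and cover this homotopy by bundle maps $TV\to TM$ which are fibrewise isomorphisms. Let $B$ be an open neighbourhood of $x$ as in definition \ref{def:approx}. By the Smale--Hirsch theorem (A1), the final bundle map is homotopic to the differential of an immersion $\iota_1:V\to B$. By (A1) again, $\iota_1$ is regularly homotopic in $M$ to the inclusion. Since $\iota_1$ takes values in $B$, it is good. So the inclusion is good, and $K$ is approximable.\qed

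\subsection{Proofs of lemmas \ref{le:ham} and \ref{le:collar}}

\begin{proof}[Proof of lemma \ref{le:ham}]
It is enough to prove one implication. By fragmentation (A2), we may assume that $\operatorname{supp}g\subset B_0\Subset B_1\Subset B$, where these sets are open, $\iota|_B$ is an embedding, and $\iota|_B$ is the uniform limit of symplectic embeddings $a_k:B\to M_k$. Let $f_k$ approximate $\iota$ on a neighbourhood $U$ of $K$. Define $f_k'$ on $g(U)$ by
\[
f'_k=\begin{cases}
a_k\circ g\circ a_k^{-1}\circ f_k\circ g^{-1}&\text{on }g(U)\cap B_1,\\
f_k&\text{on }g(U)\setminus\overline{B_0}=U\setminus\overline{B_0}.
\end{cases}
\]
By lemma \ref{le:deg}, the map $a_k^{-1}\circ f_k$ is defined on $U\cap B_1$ for large $k$, and it converges uniformly to the identity. In particular it sends $(U\cap B_1)\setminus\overline{B_0}$ outside the support of $g$, so the two formulas agree on the overlap. The maps $f_k'$ are symplectic immersions converging uniformly to $\iota$.
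\end{proof}

\begin{proof}[Proof of lemma \ref{le:collar}]
Write $W=\{\rho\leqslant0\}$, where $\rho:V\to\R$ has $0$ as a regular value. Let $\theta^t$ be the Hamiltonian flow of $\rho$ on $\partial W$. We first push $W$ into its interior, except for finitely many boxes. We then slide these boxes into immersed strips of infinite area.

\medskip\noindent\textbf{Step I: pushing the boundary inwards.}
There are finitely many pairwise disjoint, arbitrarily small, closed discs $T_j\subset\partial W$, transverse to $\theta^t$, whose union meets every orbit. To find them, cover $\partial W$ by finitely many flow boxes and treat their transversals one at a time. A neighbourhood of any point of the next transversal can be slid along the flow, off the discs already chosen. Finitely many such neighbourhoods cover this transversal, and distinct sliding times make them disjoint.

Near $T_j$ take Darboux coordinates $(z,x,y)\in\R^{2n-2}\times\R^2$ with $y=\rho$. We may arrange that these charts have disjoint domains $B_j^+\times(-3a,3a)^2$ and that $T_j\subset\Int B_j\times\{0\}$, where $B_j$ is a closed ball in the open ball $B_j^+$. Put $R=[-a,a]^2$ and $Q_j=B_j\times R$.

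Let $\kappa\geqslant0$ be a smooth function on $\partial W$, positive on the $T_j$ and supported in $\bigcup\Int Q_j$. For large $T$ the average $\bar\kappa=\frac1T\int_0^T\kappa\circ\theta^t\,dt$ is everywhere positive. The function
\[
H=\frac1T\int_0^T(T-t)\,\kappa\circ\theta^t\,dt
\]
has derivative $\bar\kappa-\kappa$ along $\theta^t$. Extend $H$ to $V$ with compact support. By antisymmetry of the Poisson bracket, $d\rho(X_H)=\kappa-\bar\kappa$ on $\partial W$. This is negative on the compact set $\partial W\setminus\bigcup\Int Q_j$. Hence, if $g$ is the flow of $H$ for a small positive time, the compact set $g(W)\setminus\bigcup\Int Q_j$ lies in $\{\rho<0\}$. So for some $0<\delta<a/3$,
\begin{equation}\label{eq:boxes}
g(W)\subset K':=\{\rho\leqslant-3\delta\}\cup\bigcup_jQ_j.
\end{equation}

\noindent\textbf{Step II: absorbing the boxes.}
Consider the open planar region
\[
S=(-2a,2a)^2\ \cup\ \big([2a,\infty)\times(-2\delta,-\delta)\big),
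\]
which is a square with an infinite strip attached. Choose an immersion $\sigma:S\to(-3a,3a)^2$ which is the identity on the square, and which sends the strip into $\{y<0\}$, winding it infinitely many times around a small annulus. Equip $S$ with the form $\sigma^*(dx\wedge dy)$. The strip then has infinite area.

There is a Hamiltonian $G_t$, compactly supported in the open disc $S'=S\cap\{y>-3\delta\}$, whose time-one map sends $R$ into $S\cap\{y<0\}$. Indeed, after enlarging $R$ slightly and rounding its corners, $R\cap S'$ is cut off from $S'$ by a proper arc. There is a second arc with the same ends, contained in $\{y<0\}$, which runs far enough into the strip to cut off the same area. By Moser's argument, a compactly supported area-preserving diffeomorphism of $S'$ takes the first region to the second. Such a diffeomorphism of a disc is Hamiltonian.

Form a manifold $V^\sharp$ by gluing the pieces $B_j^+\times S$ to $\{\rho<-2\delta\}$ along their common open subsets $B_j^+\times(S\cap\{y<-2\delta\})$. It is Hausdorff, because the frontier of this subset in $B_j^+\times S$ lies at height $y=-2\delta$. The inclusion of $\{\rho<-2\delta\}$ and the maps $\id\times\sigma$ define a symplectic immersion $p:V^\sharp\to V$. A neighbourhood of $K'$ is contained in both $V$ and $V^\sharp$, and $p$ is the identity there.

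On each $B_j^+\times S$, multiply $G_t$ by a cut-off function of $z\in B_j^+$ equal to $1$ near $B_j$. This gives a compactly supported Hamiltonian on $V^\sharp$. Its time-one map $g^\sharp$ fixes $\{\rho\leqslant-3\delta\}$ and sends $Q_j$ into $B_j\times(S\cap\{y<0\})$. Therefore $p(g^\sharp(K'))$ is a compact subset of $\Int W$. By hypothesis, $\iota\circ p$ is approximable near $g^\sharp(K')$, and by lemma \ref{le:ham} it is approximable near $K'$. So $\iota$ is approximable near $K'$. We conclude by \eqref{eq:boxes} and a second application of lemma \ref{le:ham}.
\end{proof}

\section{$\mathcal C^0$-rigidity along a divisor}\label{sec:rig}

We now prove theorem \ref{thm:rig}. Its hypotheses pass to subsequences, so it suffices to establish the conclusions along a subsequence. We extract subsequences freely, and $k$ is always assumed large.

\subsection{The neighbourhood of the divisor}

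Write $D=\Sigma_1\cup\dots\cup\Sigma_m$. By the symplectic neighbourhood theorem for orthogonal configurations (see \cite[Section 5]{McL}), each $\Sigma_i$ has a tubular neighbourhood $p_i:\{\rho_i<r_0\}\to\Sigma_i$ in which
\[
\om=p_i^*(\om|_{\Sigma_i})+d(\rho_i\alpha_i).
\]
Here the tube is a disc bundle in a Hermitian line bundle, $\rho_i=\pi|\cdot|^2$, and $\alpha_i$ is a connection form of period $1$. We can require the following.
\begin{itemize}
\item Two tubes overlap only in standard polydiscs $\D(r_0)^2$ centred at the crossings. There the two functions $\rho_i$ are $\pi|z_1|^2$ and $\pi|z_2|^2$, and the $p_i$ are coordinate projections.
\item Away from these polydiscs, the $i$-th tube contains a standard polydisc $\Delta_i=\D(r_0)^2$ with coordinates $(z,w)$, in which $\rho_i=\pi|z|^2$ and $p_i=w$. Its closure is approximable.
\item On the horizontal planes, $\om\geqslant\frac12p_i^*(\om|_{\Sigma_i})$.
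\end{itemize}
Put $\rho_i=\infty$ outside the $i$-th tube, and $\rho=\min_i\rho_i$. For $0<r<r_0$ let
\[
N_r=\{\rho<r\},\qquad W_r=\{\rho\geqslant r\},\qquad
\Sigma_i(r)=\Sigma_i\cap\bigcap_{j\neq i}\{\rho_j\geqslant r\},
\]
and let $P(r)$ be the union of the closed polydiscs $\overline{\D}(r)^2$ centred at the crossings. The set $N_r$ retracts onto $D$, which consists of aspherical surfaces glued at points. So \emph{the components of $N_r$ are aspherical}. In particular, every sphere in $N_r\subset M_k$ has zero $\om_k$-area.

Choose a complex structure on each $\Sigma_i$, standard in the above polydiscs. Its horizontal lift and the complex structure of the fibres give an integrable complex structure on the tube, for which $p_i$ is holomorphic. After shrinking $r_0$, extend these structures to an $\om$-compatible almost complex structure $J_0$ on $M$.

By monotonicity there is $\eps_0>0$ with the following property, where the polydiscs are taken in any $\Delta_i$. A proper $J_0$-curve in $M\setminus\overline\D(r_0/4)^2$ which has a point outside $\D(r_0/2)^2$ has area at least $\eps_0$. We fix
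\[
0<\eps<\min(\eps_0,r_0/100).
\]

By hypothesis, lemma \ref{le:deg} and a diagonal argument, there are $\delta_k\to0$ and symplectic embeddings
\[
e_k:\Int W_{\delta_k}\to M_k
\]
whose uniform distance to the inclusion tends to $0$. Put $N_r^k=M_k\setminus e_k(W_r)$. By lemma \ref{le:deg}, for fixed $r<r'<r''$ and large $k$,
\begin{equation}\label{eq:nest}
\overline{N_r}\subset N^k_{r'},\qquad\overline{N^k_{r'}}\subset N_{r''}.
\end{equation}
When we describe curves in $M_k$ by means of $\rho$, $p_i$ or the coordinates above, we refer to their preimages under $e_k$.

\subsection{Proof of theorem \ref{thm:rig}}

The main point is the following statement, proved in paragraph \ref{sec:prop}.

\begin{proposition}\label{prop:diffeo}
There are diffeomorphisms $F_k:M\to M_k$ such that:
\begin{itemize}
\item[(i)] $F_k=e_k$ on $W_{6\eps}$;
\item[(ii)] $F_k^*\om_k$ is positive on the fibres of $p_i$ over $\Sigma_i(6\eps)$, and on both families of coordinate discs in $P(6\eps)$;
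\item[(iii)] the integral $\nu_{i,k}$ of $F_k^*\om_k-\om$ over these fibres tends to $0$.
\end{itemize}
\end{proposition}

We first check that $F_k$ is homotopic to the identity. On $W_{6\eps}$ we use short geodesics. Along $\partial N_{6\eps}$ this homotopy stays in $N_{7\eps}$, and both $F_k$ and the identity map $\overline{N_{6\eps}}$ into $N_{7\eps}$, by \eqref{eq:nest}. The pair $(\overline{N_{6\eps}},\partial N_{6\eps})$ is $1$-connected and $N_{7\eps}$ is aspherical. So there is no obstruction to extending the homotopy over $N_{6\eps}$.

The form $F_k^*\om_k-\om$ is supported in $\overline{N_{6\eps}}$. Its class is therefore a combination of the Thom classes of the $\Sigma_i$, and by (iii),
\[
[\om_k]-[\om]=\sum_i\nu_{i,k}\,\mathrm{PD}[\Sigma_i]\longrightarrow0.
\]

Now fix $k$ and put $\Omega_s=(1-s)\om+sF_k^*\om_k$ for $s\in[0,1]$. These forms may be degenerate, and we correct them by enlarging the base of the tubes. Let $g\geqslant0$ be a smooth function with smooth square root, such that $g=0$ on $[0,6\eps]$, $g'>0$ on $(6\eps,\infty)$, and $g(r)=r$ for $r\geqslant7\eps$. Let $c:M\to M$ be the fibrewise radial map which replaces each $\rho_i$ by $g(\rho_i)$. Put $\beta=c^*\om$. Since $c$ is homotopic to the identity, $[\beta]=[\om]$. Away from the crossings and near them we have, respectively,
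\[
\beta=p_i^*(\om|_{\Sigma_i})+d\big(g(\rho_i)\alpha_i\big),\qquad
\beta=g'(\pi|z_1|^2)\,dx_1\wedge dy_1+g'(\pi|z_2|^2)\,dx_2\wedge dy_2.
\]
Thus $\beta^2\geqslant0$. We distinguish three regions.
\begin{itemize}
\item On $W_{6\eps}$ we have $\Omega_s=\om$ and $\beta\wedge\om\geqslant0$.
\item On $P(6\eps)$ we have $\beta=0$. By (ii), $\om\wedge F_k^*\om_k>0$ there, so $\Omega_s^2>0$.
\item On $\overline{N_{6\eps}}\setminus P(6\eps)$, the form $\beta$ is the pull-back by $p_i$ of a positive area form. By (ii), $\beta\wedge\Omega_s>0$ there.
\end{itemize}
So $\beta\wedge\Omega_s\geqslant0$ everywhere, with strict inequality on the compact subset of $M\times[0,1]$ where $\Omega_s^2\leqslant0$. Since
\[
(\Omega_s+t\beta)^2=\Omega_s^2+2t\,\beta\wedge\Omega_s+t^2\beta^2,
\]
the form $(\Omega_s+t\beta)/(1+t)$ is symplectic for $s\in\{0,1\}$ and all $t\geqslant0$, and also for all $s$ when $t=T$ is large. Following the path
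\[
(s,t):\quad(0,0)\to(0,T)\to(1,T)\to(1,0),
\]
we join $\om$ to $F_k^*\om_k$ through symplectic forms. If $[\om_k]=[\om]$, all these forms are cohomologous, and Moser's theorem isotopes $F_k$ to a symplectomorphism.\qed

\subsection{Proof of proposition \ref{prop:diffeo}}\label{sec:prop}

We proceed in four steps. We find one small holomorphic disc across each tube, and close it up to an embedded sphere of square zero. The deformations of this sphere rule the tube away from the crossings. The crossings are treated last. We have no control on the almost complex structure in the thin region $N^k_{\delta_k}$, and we use only its topology.

\medskip\noindent\textbf{Step I: a holomorphic disc.}
Consider the Lagrangian tori $L_i=\partial\D(\eps)\times\partial\D(2\eps)\subset\Delta_i$. Choose $\om_k$-compatible almost complex structures $J_k$ on $M_k$ such that $e_k^*J_k\to J_0$ in $\mathcal C^\infty_{\rm loc}(M\setminus D)$. Choose them generic in the sense of (A6) for all the tori $e_k(L_i)$.

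For every $\eta>0$, a Hamiltonian compactly supported in $\Delta_i$, of Hofer norm less than $\eps+\eta$, displaces a neighbourhood of $L_i$: displace $\overline\D(\eps)$ in the $z$-plane and cut off in $w$. Let $a_k:\Delta_i\to M_k$ be symplectic embeddings converging to the inclusion. For large $k$ the torus $a_k^{-1}(e_k(L_i))$ lies in the displaced neighbourhood. So the displacement energy of $e_k(L_i)$ is at most $\eps+o(1)$. By Chekanov's theorem (A3), there is a non-constant $J_k$-holomorphic curve $u_k$ of area at most $\eps+o(1)$, which is either a sphere or a disc with boundary on $e_k(L_i)$.

By (A4), the $u_k$ converge in $M\setminus(D\cup L_i)$ to a proper $J_0$-curve of area at most $\eps$. By (A5), its closure $C$ in $M\setminus L_i$ is again a $J_0$-curve.

\begin{claim}\label{cl:disc}
The $u_k$ are discs, and $C=\D(\eps)\times\{w_0\}$ with multiplicity one, for some $w_0\in\partial\D(2\eps)$. In particular, the area of $u_k$ tends to $\eps$.
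\end{claim}

\begin{proof}
Since $\eps<\eps_0$, the curve $C$ lies in $\D(r_0/2)^2$. So it is a bounded analytic curve in $\mathbb C^2\setminus L_i$. On each irreducible component, the function $w$ is proper over the complement of $\partial\D(2\eps)$. If it were non-constant, its image would contain $\D(2\eps)$, and the area would be at least $2\eps$. Hence $w$ is constant on the component, which must then be a disc $\D(\eps)\times\{w_0\}$ with $w_0\in\partial\D(2\eps)$. By the area bound, $C$ is either empty or one such disc with multiplicity one.

In both cases $u_k$ avoids $e_k(W_{3r_0/4})$. By \eqref{eq:nest} it lies in an aspherical set, so it is not a sphere. If $C$ were empty, the disc $u_k$ would miss the boundary of a small tubular neighbourhood of $e_k(L_i)$. It would then lie in this neighbourhood and have zero area, which is impossible.
\end{proof}

By (A4), the part of $u_k$ in $\{\eps/8\leqslant\rho\leqslant7\eps/8\}$ is a single annulus, covered once. It is a graph $w=\varphi_k(z)$, where $\varphi_k\to w_0$ in $\mathcal C^\infty$. So $u_k$ is somewhere injective, and (A6) gives the following bound on its Maslov index:
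\begin{equation}\label{eq:maslov}
\mu(u_k)\geqslant2.
\end{equation}
The circle $\rho=\eps/4$ on this graph cuts $u_k$ into an \emph{inner disc}, which lies in $\overline{N^k_{\eps/4}}$, and an \emph{outer annulus}. By claim \ref{cl:disc}, the outer annulus lies in the subset $(\D(3\eps)\setminus\overline\D(\eps/8))^2$ of $\Delta_i$, which retracts onto $L_i$. Consequently $\partial u_k$ is homotopic in the torus to $\partial\D(\eps)\times\{w_0\}$.

\medskip\noindent\textbf{Step II: an embedded sphere.}
Let $Z$ be the open symplectic manifold obtained from $N_\eps$ by performing, for each $i$, the symplectic cut along $\{\rho_i=\eps\}$ over $\Int\Sigma_i(2\eps)$. In other words, we add this part of the boundary of $N_\eps$ and collapse its circle fibres. Thus $Z$ contains, as an open subset, a sphere bundle
\[
p_i:X_i\to\Int\Sigma_i(2\eps)
\]
whose fibres have area $\eps$. Its section at infinity $\Sigma_i^\infty$ is a closed subset of $Z$, which we identify with the base. Define $Z_k$ by performing the same operation on $N^k_\eps$, by means of $e_k$. Then $e_k$ identifies any compact subset of $Z\setminus D$ with a subset of $Z_k$ for large $k$.

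Choose a compatible almost complex structure $J_Z$ on $Z$, equal to $J_0$ on $N_{3\eps/4}$, and obtained on $X_i$ from $J_0$ by a rotationally symmetric change of the complex structure of the fibres. Then $X_i$ is a holomorphic sphere bundle, and $\Sigma_i^\infty$ is a holomorphic section.

Using a fixed cut-off function, extend $\varphi_k|_{\{\rho\leqslant\eps/3\}}$ to a function equal to $w_0$ for $\rho\geqslant\eps/2$. The inner disc, together with the graph of this function over $\{\rho\geqslant\eps/4\}$, forms a sphere $v_k$ in $Z_k$. Let $A_i\in H_2(Z_k)$ be its class. By Stokes' theorem, $v_k$ and $u_k$ have the same area. Hence
\begin{equation}\label{eq:class}
\om_k(A_i)\to\eps,\qquad A_i\cdot\Sigma_j^\infty=\delta_{ij}.
\end{equation}
The modified graphs converge smoothly to $J_Z$-curves, and they lie in disjoint regions for different $i$. So there are compatible almost complex structures $J_k'$ on $Z_k$ which make all the spheres $v_k$ holomorphic, equal $J_k$ on $N^k_{\eps/3}$ and $J_Z$ outside $N^k_{3\eps/4}$, and converge to $J_Z$ in $\mathcal C^\infty_{\rm loc}(Z\setminus D)$.

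\begin{claim}\label{cl:emb}
We have $A_i\cdot A_j=0$ for all $i,j$. Moreover $c_1(A_i)=2$, and $v_k$ is embedded.
\end{claim}

\begin{proof}
For $w\in\D(r_0/2)$ form a continuous sphere $S_w$ in $Z_k$ from three pieces. The first is the image under $e_k$ of the part $\{\rho\geqslant\eps/4\}$ of the fibre of $X_i$ over $w$. The second is the disc $\overline\D(\eps/4)\times\{w\}\subset M$, regarded as a subset of $M_k$. The third is the cylinder of short geodesics between the two boundary circles.

The spheres $S_w$ are all homotopic. For fixed distinct values of $w$, or for different $i$, they are disjoint when $k$ is large. By \eqref{eq:nest}, the inner disc of $v_k$ and the last two pieces of $S_{w_0}$ lie in the aspherical set $N_{\eps/3}\subset Z_k$. The remaining parts of $v_k$ and $S_{w_0}$ are close to each other. So $v_k$ is homotopic to $S_{w_0}$, and the intersection numbers vanish.

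The coordinates $(z,w)$ trivialize the tangent bundle along the outer annulus of $u_k$. Let $d$ be the first Chern number of the inner disc relative to this trivialization. Comparison with the standard disc and the standard fibre gives $\mu(u_k)=2+2d$ and $c_1(A_i)=2+d$. By \eqref{eq:maslov}, $d\geqslant0$. The sphere $v_k$ is simple, and the adjunction inequality (A6) reads $0\leqslant A_i\cdot A_i-c_1(A_i)+2=-d$. So $d=0$ and $v_k$ is embedded.
\end{proof}

\noindent\textbf{Step III: ruling the tubes.}
By \eqref{eq:class} and positivity of intersections, a $J_k'$-sphere in class $A_i$ meets $\Sigma_i^\infty$ once, transversally. It is therefore simple, and embedded by adjunction. Since $Z_k$ is not compact, we need to locate these spheres.

\begin{claim}\label{cl:conv}
Let $C_k$ be $J_k'$-spheres in class $A_i$ which meet $\Sigma_i^\infty$ at points $q_k\in\Sigma_i(4\eps)$, with $q_k\to q$. Then $C_k$ converges in $Z\setminus D$ to the fibre of $X_i$ over $q$, with multiplicity one.
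\end{claim}

\begin{proof}
Any limit given by (A4) contains $q$ and has area at most $\eps$. By (A5), its closure meets $X_i$ in an analytic curve. Since $p_i:X_i\to\Int\Sigma_i(2\eps)$ is proper and holomorphic, each irreducible component is a fibre or projects onto the base. In the second case its area would be at least $r_0/2>\eps$. So the limit contains the fibre over $q$, and this fibre accounts for all of its area.
\end{proof}

Remove from $Z$, near each crossing, the open box where $\pi|z_1|^2$ and $\pi|z_2|^2$ both lie in $(\eps/4,3\eps)$. What remains is compact, and so is the corresponding subset $Z_k^c\subset Z_k$. The frontier of the boxes in $Z$ is a compact subset of $Z\setminus D$ which misses the fibres over $\Sigma_i(4\eps)$. Claim \ref{cl:conv} applies to any subsequence. Together with (A4) and the connectedness of spheres, it gives the following statement, uniformly as $k\to\infty$.
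\begin{itemize}
\item[$(*)$] Every $J_k'$-sphere in class $A_i$ through a point $q\in\Sigma_i(4\eps)\subset\Sigma_i^\infty$ lies in $Z_k^c$. Its part outside $N^k_{\eps/2}$ is a $\mathcal C^1$-small graph over the part $\{\rho\geqslant\eps/2\}$ of the fibre over $q$.
\end{itemize}

Fix $k$ large, and consider the set of points $q\in\Sigma_i(4\eps)$ lying on such a sphere. It contains $w_0$, and it is open by (A6). It is also closed. Indeed, by $(*)$ a sequence of such spheres has a Gromov limit. By \eqref{eq:class} and positivity of intersections, exactly one non-constant component of this limit meets $\bigcup_j\Sigma_j^\infty$. Any other one would be a sphere of positive area in $N^k_\eps\subset N_{2\eps}$, which is impossible. So the limit is a single sphere in class $A_i$.

As $\Sigma_i(4\eps)$ is connected, there is a sphere $C_q$ through each of its points. By claim \ref{cl:emb}, these spheres are unique and pairwise disjoint, also for different $i$. By (A6), they smoothly foliate their union.

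We now straighten this foliation near $\Sigma_i^\infty$. Let $\psi$ be a fixed smooth fibrewise radial self-map of $X_i\cap\{\rho\geqslant\eps/2\}$, which is the identity near $\{\rho=\eps/2\}$ and collapses $\{\rho\geqslant3\eps/4\}$ onto $\Sigma_i^\infty$. Put
\[
\widetilde C_q=(C_q\cap N^k_{\eps/2})\cup\psi^{-1}(C_q).
\]
In a unitary trivialization of $X_i$ near $q$, the outer part of $C_q$ is the graph of a map $\phi$ from the fibre to the base, $\mathcal C^1$-close to the constant $q$. The outer part of $\widetilde C_q$ is the graph of $\phi\circ\psi$. So $\widetilde C_q$ is an embedded symplectic sphere in class $A_i$, and it coincides with the fibre over $q$ in $\{\rho\geqslant3\eps/4\}$. The map $\psi$ is transverse to the $C_q$, because it is the identity in the base directions. Hence the $\widetilde C_q$ are still the leaves of a smooth foliation.

Undoing the cut, we obtain disjoint disc bundles in $\overline{N^k_\eps}$ over the surfaces $\Sigma_i(4\eps)$, with symplectic fibres which are standard near their boundaries. By Smale's theorem (A2), the identification $e_k$ near the boundaries extends to an isomorphism of disc bundles. Together with $e_k$, this gives an embedding
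\[
E:M\setminus P(4\eps)\to M_k.
\]
It equals $e_k$ where $\rho\geqslant7\eps/8$, and $E^*\om_k$ is positive on the fibres of $p_i$ over $\Int\Sigma_i(4\eps)$. The integral of $E^*\om_k-\om$ over these fibres is $\om_k(A_i)-\eps$, which tends to $0$. If $D$ has no crossings, we take $F_k=E$.

\medskip\noindent\textbf{Step IV: the crossings.}
Regard $\D(9\eps)$ as a disc in a symplectic sphere $(\Sph,\om_\Sph)$ of area $10\eps$, and choose a point $\infty$ outside its closure. For each crossing take a copy of $Q=(\Sph\times\Sph)\setminus\overline\D(4\eps)^2$. Glue these copies to
\[
M_k\setminus E\big(M\setminus\Int P(7\eps)\big)
\]
along $\Int P(7\eps)\setminus P(4\eps)$, by means of $E$. The result is a closed, possibly disconnected, manifold $Y$.

We extend $\om_k$ over each $Q$. On $Q\cap\D(9\eps)^2$, the form $E^*\om_k$ differs from the product form only in the region $\{\pi|z_1|^2\leqslant7\eps/8\}$ and in the symmetric region. These two regions are disjoint in $Q$. Let $\sigma$ be an area form on $\D(\eps)$, standard near the boundary, with total area equal to the $E^*\om_k$-area of the discs $\D(\eps)\times\{z_2\}$. In the first region we can write
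\[
E^*\om_k=\sigma(z_1)+\om_\Sph(z_2)+d\gamma,
\]
where $\gamma$ vanishes near $\{\pi|z_1|^2=\eps\}$. Replace $\gamma$ by $\kappa(z_2)\gamma$, where $\kappa:\Sph\to[0,1]$ equals $1$ near $\overline\D(7\eps)$ and is supported in $\D(8\eps)$. The resulting closed form is defined for all $z_2\notin\overline\D(4\eps)$, and is positive in the $z_1$-direction. Do the same in the symmetric region, and use the product form elsewhere.

Next add $\Lambda\,(b(z_1)+b(z_2))$, where $b\geqslant0$ is a $2$-form on $\Sph$, supported in $\D(9\eps)\setminus\overline\D(7\eps)$ and positive on the closure of $\{0<\kappa<1\}$. For large $\Lambda$ we get a symplectic form on $Y$. The spheres $\Sph\times\{z\}$ and $\{z\}\times\Sph$ with $z\notin\overline\D(4\eps)$ are symplectic, and they meet orthogonally. Choose a compatible $J$ on $Y$ which makes them holomorphic for $z\notin\D(5\eps)$.

Since $M_k$ is connected, every component $Y_0$ of $Y$ contains a copy of $Q$. So it contains two symplectic spheres $A=\Sph\times\{\infty\}$ and $B=\{\infty\}\times\Sph$, of square zero, with $A\cdot B=1$. By (A7), $Y_0$ is a blow-up of a ruled surface with fibre $A$. The base is a sphere, since $B$ maps to it with degree one. In particular $b^+(Y_0)=1$, so $Y_0$ contains only one copy of $Q$. The Euler characteristic of $Y_0$ is $4$ plus the number of blow-ups. On the other hand $\chi(M_k)=\chi(M)$, so $\chi(Y)$ is $4$ times the number of crossings. Hence there are no blow-ups, and $A,B$ form a basis of $H_2(Y_0;\Z)$.

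We can now use Gromov's argument \cite{Gr}. Every $J$-curve in $Y_0$ intersects $A$ and $B$ non-negatively, so its class is a combination of $A$ and $B$ with non-negative coefficients. Thus spheres in these two classes cannot bubble. By (A6), each class foliates $Y_0$, and leaves of the two foliations meet exactly once, transversally. Let $G(z_1,z_2)$ be the intersection point of the $B$-leaf through $(z_1,\infty)$ with the $A$-leaf through $(\infty,z_2)$. This defines a diffeomorphism $G:\Sph\times\Sph\to Y_0$.

For $z\notin\D(5\eps)$, the map $G$ preserves the spheres $\Sph\times\{z\}$ and $\{z\}\times\Sph$, and it is the identity where both coordinates lie outside $\D(5\eps)$. In particular it sends $\D(7\eps)^2$ onto the part of $Y_0$ which comes from $M_k$. For $z_2\notin\D(5\eps)$ we have $G(z_1,z_2)=(g_{z_2}(z_1),z_2)$, where $g_{z_2}$ is compactly supported in $\D(6\eps)$. By Smale's theorem we can modify this family, keeping this support condition, so that it is unchanged for $\pi|z_2|^2\leqslant6\eps$ and is the identity for $\pi|z_2|^2$ near $7\eps$. Do the same with the two coordinates exchanged.

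Define $F_k$ to be the modified map $G$ on $\Int P(7\eps)$, and $E$ elsewhere. It is a diffeomorphism $M\to M_k$ which satisfies (i). It differs from $E$ on the fibres over $\Sigma_i(6\eps)$ by reparametrizations which are the identity near their boundaries. This gives (iii) and the first half of (ii). Finally, $F_k$ sends the coordinate discs of $P(6\eps)$ to $J$-holomorphic discs. It respects their orientations, because $G$ is the identity on an open set. This gives the second half of (ii).\qed

\section{Proofs of theorems \ref{thm:main} and \ref{thm:stab}}\label{sec:end}

\begin{proposition}\label{prop:div}
Every closed simply connected symplectic $4$-manifold $M$ contains a divisor $D$ such that the inclusion $M\setminus D\to M$ is null-homotopic.
\end{proposition}

\begin{proof}
Choose a rational symplectic form $\om_0$ close to $\om$, and an $\om_0$-compatible almost complex structure $J$ tamed by $\om$. Let $\mathcal L$ be a Hermitian line bundle whose Chern form is a positive multiple of $\om_0$. Let $\mathcal E_0$ be the trivial line bundle, and let $\mathcal E_1,\dots,\mathcal E_b$ be line bundles whose Chern classes form a basis of $H^2(M;\Z)$.

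Apply (A8) successively to the bundles $\bigoplus_{i\in I}\mathcal E_i$ with $1\leqslant|I|\leqslant3$. At each stage take the perturbation small enough to preserve the transversality already obtained. For large $\ell$, the zero sets $\Sigma_i$ of the resulting sections of $\mathcal E_i\otimes\mathcal L^\ell$ are connected surfaces with tangent planes $O(\ell^{-1/2})$-close to $J$-complex lines. They meet pairwise at angles bounded below, and there are no triple points. So they are $\om$-symplectic and intersect positively. By (A8) we may make the intersections orthogonal.

The numbers $\Sigma_i\cdot\Sigma_j$ grow like $\ell^2$. So $D=\bigcup\Sigma_i$ is connected, and each $\Sigma_i$ has positive genus by the adjunction formula. The classes $\mathrm{PD}[\Sigma_i]$ generate $H^2(M;\Z)$, since $\mathrm{PD}[\Sigma_i]-\mathrm{PD}[\Sigma_0]=c_1(\mathcal E_i)$.

The set $M\setminus D$ deformation retracts onto the complement $W$ of an open regular neighbourhood of $D$. As $M$ is simply connected, the obstructions to contracting $W\to M$ lie in $H^j(W;\pi_j(M))$, $j=2,3,4$. The first one is the restriction of a class in
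\[
H^2(M;\pi_2(M))=H^2(M;\Z)\otimes\pi_2(M).
\]
It vanishes because each $\mathrm{PD}[\Sigma_i]$ restricts to zero on $W$. For any coefficient group we have $H^3(W)\cong H_1(W,\partial W)\cong H_1(M,D)=0$, since $M$ is simply connected and $D$ is connected. Finally $H^4(W)=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:stab}]
Take $D$ as in proposition \ref{prop:div}. By theorem \ref{thm:flex}, every compact subset of $M\setminus D$ is approximable. So theorem \ref{thm:rig} applies.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Identify the underlying spaces of $M$ and $M'$ by $h$. The constant sequence $M_k=M'$ converges locally to $M$. By theorem \ref{thm:stab}, the constant sequence $h^*[\om']$ converges to $[\om]$, so these two classes are equal. The last assertion of theorem \ref{thm:stab} then provides a symplectomorphism homotopic to $h$.
\end{proof}

\appendix
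\section{Results quoted from the literature}\label{app}

\begin{description}
\item[(A1) Smale--Hirsch theorem \cite{EM}.] Let $V$ and $M$ have the same dimension, and suppose that $V$ has no closed component. The differential induces a bijection from regular homotopy classes of immersions $V\to M$ to homotopy classes of bundle maps $TV\to TM$ which are fibrewise isomorphisms.

\item[(A2) Diffeomorphism groups.] The time-one map of a compactly supported Hamiltonian is a finite product of such maps, each supported in a member of a prescribed open cover \cite{Ba}. The group of compactly supported diffeomorphisms of the open $2$-disc is weakly contractible \cite{Sm}.

\item[(A3) Chekanov's theorem \cite{Ch}.] Let $L$ be a closed Lagrangian submanifold of a closed symplectic manifold, and $J$ a compatible almost complex structure. The displacement energy of $L$ is at least the infimum of the areas of non-constant $J$-holomorphic spheres and discs with boundary on $L$.

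\item[(A4) Compactness in an open manifold \cite{Ta,Fi}.] Let $J_k$ be compatible almost complex structures, defined on open sets exhausting a symplectic $4$-manifold, and converging to $J$ in $\mathcal C^\infty_{\rm loc}$. Let $C_k$ be proper $J_k$-curves in these sets, of genus zero and bounded area, counted with multiplicity. A subsequence converges to a proper $J$-curve $C$ with multiplicities, possibly empty, both as currents and locally in the Hausdorff sense. The area of $C$ is at most the lower limit of the areas. Near a smooth point of $C$ of multiplicity one, the $C_k$ are graphs of multiplicity one and converge smoothly. The last assertion is Allard's regularity theorem \cite{Al}, since the curves are minimal surfaces.

\item[(A5) Bishop's theorem \cite{Bi}.] Let $D$ be an analytic curve in a complex surface $X$. The closure in $X$ of an analytic curve of finite area in $X\setminus D$ is analytic.

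\item[(A6) Holomorphic curves in dimension four \cite{MS,HLS,We}.] Distinct irreducible $J$-curves intersect positively, and a local intersection number equals $1$ only at a transverse point. A simple $J$-sphere in class $A$ satisfies $A\cdot A-c_1(A)+2\geqslant0$, with equality exactly when it is embedded. For any $J$, the $J$-spheres close to an embedded $J$-sphere of square zero smoothly foliate a neighbourhood of it. For generic compatible $J$, the somewhere injective discs of Maslov index $\mu$ with boundary on a given Lagrangian form a manifold of dimension $\mu-1$. For a torus $\mu$ is even, so such discs have $\mu\geqslant2$.

\item[(A7) McDuff's theorem \cite{Mc,We}.] A closed connected symplectic $4$-manifold containing an embedded symplectic sphere of square zero is obtained by finitely many blow-ups, possibly none, from a sphere bundle over a surface. The given sphere represents the fibre class.

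\item[(A8) Symplectic surfaces \cite{Do,Au,Go}.] Let $\mathcal L$ be a Hermitian line bundle on a closed $4$-manifold whose Chern form is symplectic. Let $J$ be compatible with this form, and $\mathcal E$ a Hermitian vector bundle. Norms on $\mathcal E\otimes\mathcal L^\ell$ use the metric rescaled by $\ell$. Any asymptotically $J$-holomorphic sequence of sections of $\mathcal E\otimes\mathcal L^\ell$ admits an arbitrarily $\mathcal C^1$-small asymptotically holomorphic perturbation which, for large $\ell$, is transverse to zero uniformly in $\ell$. The zero sets have tangent planes $O(\ell^{-1/2})$-close to complex subspaces, and they are connected when $\mathcal E$ has rank one \cite{Au}. Transverse positive intersections of symplectic surfaces can be made orthogonal by a small isotopy through such configurations \cite[Lemma 2.3]{Go}.
\end{description}

\end{document}
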